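# Which processes can be found in a Brownian path?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pitman and Tang asked which laws occur as the law of $(B_{T+u}-B_T)_{0\le u\le1}$ for a random time $T$. We give necessary and sufficient conditions and use them to find two sharp thresholds. The Bessel process of dimension $\delta$ occurs if and only if $|\delta-5|<2\sqrt2$. A first passage bridge with a random endpoint occurs if and only if the law of the endpoint charges no set of logarithmic capacity zero. We also answer their question about embeddings with finite mean, and show that their waiting time for first passage walks has order $n\log n$, with an explicit constant.

## 1. Introduction

Let $B$ be a two-sided Brownian motion, with law $P$ on $\Omega=\{\omega\in C(\mathbb R):\omega(0)=0\}$. Put $\theta_t\omega=\omega(t+\cdot)-\omega(t)$. The *window* $X_t=(\theta_tB)|_{[0,1]}$ takes values in $\mathcal C=\{w\in C[0,1]:w(0)=0\}$, and its law is Wiener measure $W$.

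An *embedding* of a law $\mu$ on $\mathcal C$ is a finite random time $T\ge0$ with $X_T\sim\mu$. We allow extra randomness. As noted in [PT1], it can be extracted from an initial piece of $B$. The embedding is *adapted* if $T+1$ is a stopping time of a right-continuous filtration in which $(B_t)_{t\ge0}$ is a Brownian motion. A Borel set $S\subset\mathcal C$ is *polar* if almost surely $X_t\notin S$ for all $t$.

### Previous results

Pitman and Tang [PT1] proved the following.

* The meander, the co-meander and the three-dimensional Bessel process are embeddable. They left open whether the last two can be embedded in finite expected time.
* The excursion, the reflected bridge, the Vervaat transforms and the first passage bridge to a fixed level are not embeddable.
* The expected waiting time for a first passage pattern of length $n$ in simple random walk lies between $cn$ and $Cn^{5/4}$. They asked for the exact asymptotics and suggested the order $n^\zeta$ with $1<\zeta<5/4$.

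In [PT2] they embedded the Brownian bridge, and included an explicit construction due to Thorisson, based on [LMT]. Last, Tang and Thorisson [LTT] embedded excursions of random length, with independent Brownian motions on both sides. I know of no later improvement of the three results listed above.

### New results

Let $P_t(w,\cdot)$ be the law of the window at time $t$ when $w\in\mathcal C$ is continued by an independent Brownian motion. This is a Markov semigroup, with $WP_t=W$ and with $P_t(w,\cdot)=W$ for $t\ge1$. For a finite measure $\mu$ on $\mathcal C$ put
$$\mu G=\int_0^1\mu P_t\,dt,\qquad \|\mu\|=\inf\{c:\mu G\le cW\}\in[0,\infty].$$
For a law $\mu$, let $Q_\mu$ be the law on $\Omega$ under which the increments on $(-\infty,0]$, $[0,1]$ and $[1,\infty)$ are independent, the middle piece has law $\mu$, and the outer pieces are Brownian.

**Theorem 1.** For a law $\mu$ on $\mathcal C$, the following are equivalent.

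* (a) $\mu$ is embeddable.
* (b) $\mu$ charges no polar set.
* (c) If $\omega\sim Q_\mu$ and $V$ is independent and uniform on $[0,1]$, then the law of $\theta_{-V}\omega$ is absolutely continuous with respect to $P$.
* (d) $\mu$ is a countable sum of measures $\mu_j$ with $\|\mu_j\|<\infty$.
* (e) $\mu$ has an adapted embedding.
* (f) There is a real-valued random time $T$ with $\theta_TB\sim Q_\mu$.

We call the law in (c) the *planted law* of $\mu$. Thus a process can be found in Brownian motion exactly when inserting it at a uniform time gives an absolutely continuous change of law.

**Theorem 2.** The Bessel process of dimension $\delta>0$, started at $0$ and run for unit time, is embeddable if and only if
$$5-2\sqrt2<\delta<5+2\sqrt2 .$$
In particular, the norm of $d$-dimensional Brownian motion is embeddable exactly for $d=3,4,5,6,7$.

For $\lambda>0$, let $\pi_\lambda$ be the law of Brownian motion conditioned to hit $-\lambda$ for the first time at time $1$. For a Borel set $A\subset(0,\infty)$ put
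$$\mathcal{FP}^A=\{w\in\mathcal C: w(u)>w(1)\text{ for }u<1,\ -w(1)\in A\}.$$

**Theorem 3.** The set $\mathcal{FP}^A$ is polar if and only if $A$ has logarithmic capacity zero. For a law $\nu$ on $(0,\infty)$, the mixture $\int\pi_\lambda\,\nu(d\lambda)$ is embeddable if and only if $\nu$ charges no Borel set of logarithmic capacity zero.

The result of [PT1] is the case of a single point.

**Theorem 4.**

1. The three-dimensional Bessel process and the co-meander have embeddings with all moments finite.
2. Every adapted embedding of either process has infinite mean.
3. The least mean of an adapted embedding of the Brownian bridge from $0$ to $\lambda\in\mathbb R$ is $2e^{\lambda^2/2}-1$.

**Theorem 5.** Let $m=m_n\equiv n \pmod 2$ with $m/\sqrt n\to\lambda>0$. Let $T_n$ be the first time at which the last $n$ steps of a simple symmetric random walk form a path that first hits $-m$ at its $n$th step. Then
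$$E\,T_n\sim\frac{e^{\lambda^2/2}}{\lambda\sqrt{8\pi}}\;n\log n .$$

This gives the asymptotics sought in [PT1, Open problem 2.3(2)] and rules out the suggested exponent $\zeta>1$.

Theorem 1 and Proposition 6 below adapt known principles of Markov potential theory to the window process. These come from work on stopping distributions [R, BC, LW] and on homogeneous random measures [F]. We give direct proofs. Theorems 2–5 are the main new results.

We use the optional section theorem [DM, IV.84] in the following form. If an optional set of times is nonempty with positive probability, then some stopping time is finite with positive probability and lies in the set whenever it is finite.

## 2. The general criterion

Let $\mathcal F_t$ be the usual augmentation of the $\sigma$-field generated by the increments of $B$ before time $t$.

**Proposition 6.** Every adapted embedding $T$ of a law $\mu$ satisfies $E[T+1]\ge\|\mu\|$. If $\|\mu\|<\infty$, there is an adapted embedding with equality.

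*Proof.* Let $T$ be an adapted embedding and let $f\ge0$. The window $X_t$ is independent of $\{T+1>t\}$. Together with the strong Markov property at $T+1$, this gives
$$W(f)\,E[T+1]=E\int_0^{T+1}f(X_t)\,dt\ \ge\ E\int_T^{T+1}f(X_t)\,dt=\mu G(f).$$
This proves the inequality.

Now suppose $c=\|\mu\|<\infty$. For $0<\eta<1$ define positive measures
$$\mu_\eta=\frac1\eta\int_0^\eta\mu P_t\,dt,\qquad \nu=\frac{cW-\mu G}{\eta}.$$
Since $\mu G-\mu GP_\eta=\eta(\mu_\eta-W)$, we have
$$\rho:=\nu+\mu_\eta=W+\nu P_\eta .$$

We use the local stopping rule of [LW]. Put $q=d\mu_\eta/d\rho$. Run the Markov chain $(X_{k\eta})_{k\ge0}$, and stop it at step $k$ with probability $q(X_{k\eta})$. Let $N$ be the step at which it stops, and put $a_k=P(X_{k\eta}\in\cdot\,,N\ge k)$. Then $a_0=W$ and $a_{k+1}=((1-q)a_k)P_\eta$. As $(1-q)\rho=\nu$, induction gives $\sum_{k\le n}a_k\le\rho$ for all $n$. Hence
$$E[N+1]\le\rho(\mathcal C)=1+(c-1)/\eta .$$
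The law of $X_{N\eta}$ is $q\sum_ka_k\le\mu_\eta$. Both sides have mass one, so they are equal. Thus $T_\eta=N\eta$ is an adapted embedding of $\mu_\eta$ with $ET_\eta\le c-1$.

The pairs $(B,T_\eta)$ are tight. Let $(B,T)$ be a subsequential limit in law as $\eta\to0$. Then $ET\le c-1$. Also $X_T\sim\mu$, because $(\omega,t)\mapsto X_t(\omega)$ is continuous and $\mu_\eta\to\mu$ weakly. Finally, adaptedness is equivalent to the independence of $(B|_{[0,s]},(T+1)\wedge s)$ and $(\theta_sB)|_{[0,\infty)}$ for every $s\ge0$. This property passes to weak limits. ∎

### Proof of Theorem 1

The implications (e)⇒(a)⇒(b) and (f)⇒(b) are immediate. For (d)⇒(e), choose $j$ with probability $\mu_j(\mathcal C)$, independently of $B$, and apply Proposition 6 to $\mu_j/\mu_j(\mathcal C)$.

**(b)⇒(c) and (f).** Call a Borel set $N\subset\Omega$ *avoided* if almost surely $\theta_tB\notin N$ for all real $t$. By stationarity it suffices to check $t\ge0$. Let $K^+$ be the kernel that replaces the increments after time $1$ by independent Brownian increments. Let $K^-$ do the same before time $0$. Put
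$$N^\pm=\{\omega:K^\pm(\omega,N)>0\}.$$

We claim that if $N$ is avoided, then so are $N^+$ and $N^-$. Membership of $N^+$ is a Borel condition on the path restricted to $(-\infty,1]$. So $\{t\ge0:\theta_tB\in N^+\}$ is optional for $(\mathcal F_{t+1})_{t\ge0}$. Suppose $N^+$ is not avoided. The section theorem gives a stopping time $\tau$ of this filtration such that $P(\tau<\infty)>0$ and $\theta_\tau B\in N^+$ on $\{\tau<\infty\}$. By the strong Markov property at $\tau+1$,
$$P(\tau<\infty,\ \theta_\tau B\in N)=E[K^+(\theta_\tau B,N);\tau<\infty]>0 .$$
This is a contradiction. The claim for $N^-$ follows by reversing time.

Let $N$ be a shift-invariant Borel set with $P(N)=0$. It is avoided, so $(N^+)^-$ is avoided. But
$$(N^+)^-=\{\omega:\omega|_{[0,1]}\in S\},\qquad S=\{w:Q_{\delta_w}(N)>0\}.$$
Thus $S$ is polar, and $\mu(S)=0$ by (b). We have shown that
$$Q_\mu(N)=0\quad\text{for every shift-invariant Borel $P$-null set }N. \tag{1}$$

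If $N_0$ is any Borel $P$-null set, then $\{\omega:\mathrm{Leb}\{t:\theta_t\omega\in N_0\}>0\}$ is invariant, and it is $P$-null by Fubini's theorem. Applying (1) to it proves (c).

Since $P$ is ergodic, (1) also says that $P$ and $Q_\mu$ agree on invariant sets. By Thorisson's theorem [T], when two laws agree on invariant sets, a random shift of a sample from the first has the second law. This is (f).

**(c)⇒(d).** Let $\Pi$ be the joint law of $(\theta_{-V}\omega,V)$. By (c) we can disintegrate it as
$$\Pi(d\omega,dt)=P(d\omega)\,dA_t(\omega),$$
where $(A_t)_{0\le t\le1}$ is finite, increasing and right-continuous. Here $A_t$ is a density of $\Pi(\,\cdot\times[0,t])$. Under that measure the increments after $t+1$ are Brownian and independent of the earlier ones. So $A_t$ is $\mathcal F_{t+1}$-measurable.

Therefore $\tau_v=\inf\{t\le1:A_t>v\}$ is a stopping time of $(\mathcal F_{t+1})$. Put $\gamma_v=P(X_{\tau_v}\in\cdot\,,\tau_v\le1)$. For $f\ge0$,
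$$\mu(f)=E\int f(X_t)\,dA_t=\int_0^\infty\gamma_v(f)\,dv .$$
By the strong Markov property,
$$\gamma_vG(f)=E\Big[\int_{\tau_v}^{\tau_v+1}f(X_t)\,dt;\ \tau_v\le1\Big]\le2W(f).$$
The measures $\mu_j=\int_j^{j+1}\gamma_v\,dv$, $j\ge0$, satisfy (d). ∎

### Two tests

**Lemma 7.** Suppose $\mu$ is embeddable and $W(\Gamma_\varepsilon)=o(\varepsilon)$ as $\varepsilon\to0$. Then $\int_0^1\mu P_{r\varepsilon}(\Gamma_\varepsilon)\,dr\to0$.

*Proof.* Use (d). The contribution of $\mu_j$ is at most $\min\{\mu_j(\mathcal C),\|\mu_j\|W(\Gamma_\varepsilon)/\varepsilon\}$. Apply dominated convergence to the sum over $j$. ∎

**Lemma 8.** Suppose that the law $\mu$ satisfies $\mu P_t=g_tW$ for all $t>0$, and that
$$\sup_{0<\varepsilon<1}\int_\varepsilon^1W(g_\varepsilon g_s)\,ds<\infty .$$
Then $\mu$ is embeddable.

*Proof.* The planted law of $\mu P_\varepsilon$ has density $D_\varepsilon=\int_0^1g_\varepsilon(X_t)\,dt$ with respect to $P$. By stationarity and the Markov property,
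$$ED_\varepsilon^2\le2\int_0^1E[g_\varepsilon(X_0)g_\varepsilon(X_t)]\,dt=2\int_0^1W(g_{\varepsilon+t}\,g_\varepsilon)\,dt .$$
This is bounded in $\varepsilon$, since $g_s=1$ for $s\ge1$. As $\varepsilon\to0$, these planted laws converge weakly to that of $\mu$. The limit therefore has a density in $L^2(P)$, and (c) holds. ∎

## 3. Bessel processes: proof of Theorem 2

Let $R$ be the Bessel process of dimension $\delta$ started at $0$, and let $\mu$ be its law on $[0,1]$.

If $\delta<2$, then $R$ is nonnegative and has at least two zeros in $(0,1)$. Such paths form a polar set, because $B$ has a unique minimum point on every interval with rational endpoints. So assume $\delta\ge2$, and put
$$\alpha=\frac{\delta-1}2,\qquad \kappa=\frac{\alpha(\alpha-1)}2 .$$
By Girsanov's theorem (see [RY, Chapter XI]), the increments on $[0,s]$ of the Bessel process started at $x>0$ have the following density with respect to Wiener measure:
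$$M_{x,s}(v)=\mathbf 1\{x+v>0\text{ on }[0,s]\}\Big(\frac{x+v(s)}x\Big)^{\alpha}\exp\Big(-\kappa\int_0^s\frac{du}{(x+v(u))^2}\Big). \tag{2}$$

### Estimates near time zero

The process $e^{s/2}R_{e^{-s}}$ is stationary. The limits of its time averages are constant, by Blumenthal's zero–one law. For $\delta>2$ we have $ER_1^{-2}=1/(\delta-2)$, so the ergodic theorem gives
$$I_t:=\int_t^1R_u^{-2}\,du\sim\frac{\log(1/t)}{\delta-2}\qquad\text{a.s. as }t\to0. \tag{3}$$

Still for $\delta>2$, Itô's formula gives
$$\log R_s-\log R_1=N_s+\tfrac{\delta-2}2\langle N\rangle_s,\qquad\langle N\rangle_s=\int_1^sR_u^{-2}\,du\qquad(s\ge1), \tag{4}$$
where $N$ is a continuous martingale with $EN_s^2<\infty$. By (4), Doob's inequality and scaling, the variables $\sup_{e^{-k-1}\le t\le e^{-k}}|\log(R_t/\sqrt t)|$ are integrable and identically distributed. The Borel–Cantelli lemma gives
$$\log R_t\sim\tfrac12\log t\qquad\text{a.s. as }t\to0. \tag{5}$$

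By scaling, $\langle N\rangle_{1/t}$ has the law of $I_t$. Write $N$ as a time-changed Brownian motion. Then (3) shows that $N_s/\sqrt{\log s}$ converges in law to $\mathcal N(0,1/(\delta-2))$ as $s\to\infty$. Since $\log R_s-\frac12\log s$ is tight, (4) yields
$$\frac{I_t-\log(1/t)/(\delta-2)}{\sqrt{\log(1/t)}}\ \Longrightarrow\ \mathcal N\Big(0,\frac4{(\delta-2)^3}\Big). \tag{6}$$

For $\delta>2$, define
$$h=\frac\alpha2-\frac\kappa{\delta-2}=\frac{(\delta-1)^2}{8(\delta-2)}.$$
Then $h<1$ if and only if $\delta^2-10\delta+17<0$, that is, $|\delta-5|<2\sqrt2$.

### Embedding when $\delta>2$ and $h<1$

For a path $w$ that is positive on $(0,1]$, let $\Lambda_t(w)=M_{w(t),1-t}(w(t+\cdot)-w(t))$. By (3) and (5),
$$\Lambda_t(R)=(R_1/R_t)^\alpha e^{-\kappa I_t}=t^{-h+o(1)}\qquad\text{a.s. as }t\to0.$$
Fix $h'\in(h,1)$. Since $\Lambda_t$ is continuous in $t\in(0,1]$, the Borel sets
$$S_j=\{w: w>0\text{ on }(0,1],\ \Lambda_t(w)\le jt^{-h'}\text{ for all }t\in(0,1]\}$$
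increase to a set of full $\mu$-measure.

Let $f\ge0$ be a function of paths on $[0,1-t]$. The Markov property of $R$ at time $t$ and (2) give
$$E[f(R_{t+\cdot}-R_t);R\in S_j]\le\int P(R_t\in dx)\,W\big(fM_{x,1-t}\mathbf 1\{M_{x,1-t}\le jt^{-h'}\}\big)\le jt^{-h'}W(f).$$
Thus $(\mu|_{S_j})P_t\le jt^{-h'}W$, and $\|\mu|_{S_j}\|\le j/(1-h')$. The restrictions of $\mu$ to $S_j\setminus S_{j-1}$ satisfy condition (d) of Theorem 1, so $\mu$ is embeddable.

### No embedding when $\delta=2$ or $h\ge1$

Choose $a$ with $P(R_1>a)\le1/4$. For $\varepsilon<1/2$ put $y=a\sqrt\varepsilon$, $L=\log(1/\varepsilon)$ and
$$\Gamma_\varepsilon=\{w:\log M_{y,1/2}(w)\ge L+L^{1/4}\}.$$
Markov's inequality gives $W(\Gamma_\varepsilon)=o(\varepsilon)$. By Lemma 7 and Fatou's lemma, it suffices to prove that
$$\liminf_{\varepsilon\to0}\mu P_{r\varepsilon}(\Gamma_\varepsilon)\ge1/4\qquad\text{for each fixed }r\in(0,1]. \tag{7}$$

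Put $t=r\varepsilon$ and $v(u)=R_{t+u}-R_t$. On $[0,1/2]$, the path $v$ has the law given by $\mu P_t$. We work on the event $\{R_t\le y\}$, which has probability at least $3/4$. On this event,
$$R_{t+u}\le y+v(u)\le R_{t+u}+y .$$
Write $O_P(1)$ for terms that are tight as $\varepsilon\to0$. By (2),
$$\log M_{y,1/2}(v)\ge\frac\alpha2L-\kappa J+O_P(1),\qquad J=\int_0^{1/2}\frac{du}{(y+v(u))^2}. \tag{8}$$

*Case $\delta>2$.* Choose $0<\gamma<\min(1,\delta-2)$, so that $ER_1^{-2-\gamma}<\infty$. Then
$$0\le\int_t^{t+1/2}R_u^{-2}\,du-J\le\int_t^\infty\big(R_u^{-2}-(R_u+y)^{-2}\big)\,du\le(2y)^\gamma\int_t^\infty R_u^{-2-\gamma}\,du .$$
The last expression has a finite mean that does not depend on $\varepsilon$. Also $\int_t^{t+1/2}R_u^{-2}\,du=I_\varepsilon+O_P(1)$. So (8) becomes
$$\log M_{y,1/2}(v)\ge hL-\kappa\Big(I_\varepsilon-\frac L{\delta-2}\Big)+O_P(1).$$
If $h>1$, the right side exceeds $L+L^{1/4}$ with probability tending to $1$. If $h=1$, then $\delta\ne3$ and so $\kappa\neq0$. By (6), that probability then tends to $1/2$. Subtracting $P(R_t>y)\le1/4$ gives (7) in both cases.

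*Case $\delta=2$.* Now $\kappa=-1/8$. For any $\eta\in(0,a)$, we have $y\le\eta\sqrt u$ when $u\ge a^2\varepsilon/\eta^2$. Hence, by the ergodic theorem,
$$\frac JL\ge\frac1L\int_{a^2\varepsilon/\eta^2}^{1/2}\frac{du}{(R_u+\eta\sqrt u)^2}\longrightarrow E(R_1+\eta)^{-2}\qquad\text{a.s.}$$
Since $ER_1^{-2}=\infty$, the limit exceeds $8$ for small $\eta$. Then (8) gives (7). ∎

## 4. First passage bridges: proof of Theorem 3

Put $k(x)=\log(1+x^{-2})$. A Borel set has positive logarithmic capacity if and only if it carries a nonzero finite measure $\rho$ of finite energy $\iint k(x-y)\,\rho(dx)\rho(dy)$. Such a measure can be taken to be a probability measure supported on a compact subset of the set.

Let $\varphi_t(x)=xt^{-3/2}e^{-x^2/2t}\mathbf 1\{x>0\}$, and let $\mathsf M$ be the law of the meander. We use its standard Markov description [DIM]. Under $\mathsf M$, the pair $(w(t),\,w(t+\cdot)-w(t))$ has law
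$$\varphi_t(x)\,\mathbf 1\{x+v>0\text{ on }[0,1-t]\}\,dx\,W(dv). \tag{9}$$
Conditioned on $w(1)=\lambda$, the meander is the three-dimensional Bessel bridge from $0$ to $\lambda$. For this bridge, the increments after time $t$ have density
$$\frac{\varphi_t(x)}{\varphi_1(\lambda)}\,\mathbf 1\{x+v>0\text{ on }[0,1-t]\},\qquad\text{where }x=\lambda-v(1-t). \tag{10}$$
The reversal $w\mapsto w(1-\cdot)-w(1)$ sends $\pi_\lambda$ to this bridge. It preserves polar sets, so by Theorem 1 it preserves embeddability.

**Step 1. If $\nu$ has finite energy and compact support in $(0,\infty)$, then $\int\pi_\lambda\,\nu(d\lambda)$ is embeddable.**

Let $Z$ be the three-dimensional Bessel bridge with endpoint $Z_1\sim\nu$, and let $\mu$ be its law. Note that $\varphi_s(x)\le C/(s+x^2)$. By (10), $\mu P_s=g_sW$ with
$$g_s(w)\le C\int\frac{\nu(d\lambda)}{s+(\lambda-w(1-s))^2},\qquad 0<s<1.$$

For $\varepsilon\le s<1$ put $\Delta=Z_1-Z_{1+\varepsilon-s}+Z_\varepsilon$. Given $Z_1$, the process $Z$ has the law of the norm of a three-dimensional Brownian bridge from $0$ to $(Z_1,0,0)$. Since $Z_1$ is bounded, $E[\Delta^2\mid Z_1]\le Cs$. We use the elementary inequality
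$$\frac1{s+(d+\Delta)^2}\le\frac{2(1+\Delta^2/s)}{s+d^2}.$$
It gives
$$W(g_\varepsilon g_s)=\mu P_\varepsilon(g_s)\le C\,E\int\frac{\nu(d\lambda)}{s+(\lambda-Z_1+\Delta)^2}\le C'\iint\frac{\nu(d\lambda)\,\nu(d\lambda')}{s+(\lambda-\lambda')^2}.$$
The integral of the right side over $s\in(0,1)$ is $C'$ times the energy of $\nu$. So Lemma 8 applies.

In particular, $\mathcal{FP}^A$ is not polar when $A$ has positive capacity.

**Step 2. If $\mathcal{FP}^A$ is not polar, then $A$ has positive capacity.**

By stationarity, with positive probability $X_t\in\mathcal{FP}^A$ for some $t\in[0,1/2]$. Write $\xi=-B_1$, $\beta=B|_{[0,1/2]}$ and $\beta'=(\theta_1B)|_{[0,1/2]}$. At such a time $t$,
$$\beta'_t=\min_{[0,t]}\beta'\qquad\text{and}\qquad\xi+\beta_t-\beta'_t\in A. \tag{11}$$
The law of $(\xi,\beta,\beta')$ is equivalent to the product of its marginals. So from now on we take $\xi$ standard normal and $\beta,\beta'$ Brownian motions on $[0,\infty)$, all independent, and (11) still holds at some time with positive probability. The section theorem gives a stopping time $\sigma$, finite with positive probability, at which (11) holds.

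Let $\tau_x=\inf\{t:\beta'_t<-x\}$ and $Y_x=\xi+x+\beta_{\tau_x}$. The variable $Y_x-\xi$ has the Cauchy density $y\mapsto x/[\pi(x^2+(y-x)^2)]$. Moreover
$$\int_0^\infty\frac{e^{-x}x\,dx}{\pi(x^2+(y-x)^2)}\ge\frac1{3\pi e}\int_0^1\frac{x\,dx}{x^2+y^2}=c\,k(y),\qquad c=\frac1{6\pi e}.$$

On $\{\sigma<\infty\}$ put $x_*=-\beta'_\sigma$ and $Y_*=\xi+\beta_\sigma-\beta'_\sigma$. The measure
$$\rho=E[e^{-x_*};\ \sigma<\infty,\ Y_*\in\cdot\,]$$
is nonzero, finite and carried by $A$. At time $\sigma$ the process $\beta'$ is at its running minimum. By the strong Markov property, conditionally on the past at $\sigma$, the process $(Y_{x_*+x}-Y_*)_{x\ge0}$ has the law of $Y-\xi$.

Each $Y_x$ has a density bounded by $1$, because $\xi$ does. Hence, for $f\ge0$,
$$\int f(y)\,dy\ge E\int_0^\infty e^{-x}f(Y_x)\,dx\ge c\int f(y)\,(k*\rho)(y)\,dy .$$
So $k*\rho\le1/c$ almost everywhere, and hence everywhere by lower semicontinuity. Thus $\rho$ has finite energy. This proves the first assertion of Theorem 3.

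**Step 3. General $\nu$.**

If $\nu$ charges a set $A$ of capacity zero, the mixture charges the polar set $\mathcal{FP}^A$. So it is not embeddable.

Conversely, suppose $\nu$ charges no set of capacity zero, and let $S$ be polar. The Borel set $A_S=\{\lambda:\pi_\lambda(S)>0\}$ has capacity zero, since otherwise Step 1 would give an embeddable law that charges $S$. Hence $\nu(A_S)=0$, and the mixture does not charge $S$. Condition (b) of Theorem 1 holds. ∎

## 5. Mean embedding times: proof of Theorem 4

Wiener measure has full support in $\mathcal C$. So if $\mu G$ has a lower semicontinuous density $u$, then $\|\mu\|=\sup_{\mathcal C}u$.

**Part 3.** For the bridge to $\lambda$, the density of $\mu G$ is
$$u(w)=e^{\lambda^2/2}\int_0^1t^{-1/2}\exp\Big(-\frac{(\lambda-w(1-t))^2}{2t}\Big)dt .$$
It is continuous. Its supremum is $2e^{\lambda^2/2}$, approached by paths that move quickly to $\lambda$ and stay there. Now apply Proposition 6.

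**Part 2.** Both laws have the form $\mu=\psi(w(1))\,\mathsf M$; see [PT1, Section 3.5]. For the Bessel process $\psi(z)=\sqrt{2/\pi}\,z$, and for the co-meander $\psi(z)=\sqrt{2/\pi}/z$. By (9), for any Borel $\psi\ge0$ the density of $\mu G$ is
$$u(w)=\int_0^1\!\!\int_0^\infty\varphi_t(x)\,\mathbf 1\{x+w>0\text{ on }[0,1-t]\}\,\psi(x+w(1-t))\,dx\,dt. \tag{12}$$
In our two cases $u$ is lower semicontinuous, by Fatou's lemma. For the Bessel process, $u$ tends to infinity along the paths $w(s)=bs$ as $b\to\infty$. For the co-meander, $u(0)=\int_0^1dt/t=\infty$. So $\|\mu\|=\infty$ in both cases, and Proposition 6 applies.

**Part 1.** We first write $\mu=\sum_{j\ge1}\mu_j$, with masses $p_j=\mu_j(\mathcal C)$, so that
$$\|\mu_j\|\le4j,\qquad p_j\le C2^{-j}. \tag{13}$$
We use (12) together with $\int\varphi_t=t^{-1/2}$ and $\varphi_t\le1/t$.

* For the Bessel process, restrict $\mu$ to $\{j-1<w(1)\le j\}$. Then $\|\mu_j\|\le2j$.
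* For the co-meander, restrict $\mu$ to $\{w(1)>1/2\}$ for $j=1$, and to $\{2^{-j}<w(1)\le2^{1-j}\}$ for $j\ge2$. Then $\|\mu_1\|\le4$, and for $j\ge2$,
$$\|\mu_j\|\le\int_0^1\min(2^jt^{-1/2},t^{-1})\,dt=2+j\log4 .$$

In both cases the bound on $p_j$ holds because $w(1)$ has density $\psi\varphi_1$. This proves (13).

*A trial of bounded duration.* By Proposition 6, $\mu_j/p_j$ has an adapted embedding $T$ with $E[T+1]\le4j/p_j$. For any event $F$ determined by a path on $[0,2]$,
$$P(\theta_{\lfloor T\rfloor}B\in F)\le\sum_{i\ge0}P(\theta_iB\in F,\ T+1>i)\le(1+E[T+1])\,P(F)\le\frac{8j}{p_j}P(F).$$
Put $s_j=p_j/(8j)$. Then $s_j$ times the law of $\big((\theta_{\lfloor T\rfloor}B)|_{[0,2]},\,T-\lfloor T\rfloor\big)$ has first marginal at most Wiener measure. Disintegrating this measure defines a randomized *trial of type $j$* on a Brownian path of length $2$. The trial succeeds with probability $s_j$. Given success, it returns a time in $[0,1)$ at which the window has law $\mu_j/p_j$.

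*Choosing among trials.* We use an exponential race, as in the Poisson functional representation [LE]. For $j,l\ge1$, perform the $l$th trial of type $j$ on the increments of $B$ over $[2i,2i+2]$, where $i=(j+l-1)^2+j$. These intervals have disjoint interiors, so the trials are independent.

Let $K_j$ be the index of the first success of type $j$. It is geometric with parameter $s_j$. The window it returns has law $\mu_j/p_j$ and is independent of the sequence $(K_i)$. Using further independent randomness, write
$$K_j=\Big\lceil \frac{\mathcal E_j}{-\log(1-s_j)}\Big\rceil,$$
where the $\mathcal E_j$ are independent standard exponential variables, independent of the returned windows.

Let $J$ minimize $\mathcal E_j/p_j$, and let $\mathcal E$ be the minimum value. Then $P(J=j)=p_j$, and $\mathcal E$ is standard exponential. Let $T^*$ be the time returned by the first success of type $J$. Then $X_{T^*}\sim\sum_j\mu_j=\mu$, and
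$$T^*\le2(J+K_J)^2\le2(J+1+8J\mathcal E)^2 .$$
By (13), all moments of $T^*$ are finite. ∎

## 6. First passage walks: proof of Theorem 5

Occurrences of the pattern come in clusters, as in Aldous's clumping heuristic [A]. We describe a cluster by a renewal process and then bound the dependence between clusters.

Let $S$ be the walk. Let $A_k$ be the event that the steps in $(k,k+n]$ form the pattern. Put $K=\min\{k\ge0:A_k\text{ occurs}\}$, so that $T_n=K+n$. Disjoint windows are independent, so $EK<\infty$. Let $N[a,b]$ be the event that no $A_k$ with $a\le k\le b$ occurs. It is the sure event if $b<a$.

By the hitting time theorem, the probability of first hitting $-x$ at time $i$ is $f_i(x)=(x/i)P(S_i=x)$, for $x\ge1$. Unimodality gives $xP(S_i=x)\le1$, so $f_i(x)\le1/i$. Consequently
$$P\big(A_k\mid\text{all steps outside }(k+n-i,k+n]\big)\le1/i,\qquad1\le i\le n. \tag{14}$$
By the local limit theorem,
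$$p:=P(A_0)=f_n(m)\sim\sqrt{2/\pi}\,\lambda e^{-\lambda^2/2}/n. \tag{15}$$

**Step 1. The renewal structure.** For independent simple random walks $S,S'$, the set
$$\mathcal R(S,S')=\{0\}\cup\{l\ge1:S_l=S'_l<\min_{j<l}S'_j\}$$
is a renewal set. By the local and central limit theorems,
$$u_l:=P(l\in\mathcal R)=\frac1l\sum_{x\ge1}xP(S_l=x)^2\sim\frac1{\pi l}\int_0^\infty xe^{-x^2}dx=\frac1{2\pi l}.$$

Let $z_M=P(\mathcal R\cap[1,M]=\emptyset)$ and $U_M=\sum_{l=0}^Mu_l$. We use the last-visit argument of Dvoretzky and Erdős [DE]. The identity $\sum_{l=0}^Mu_lz_{M-l}=1$ gives $z_MU_M\le1$, and so $z_M\to0$. The same identity at $2M$ gives
$$1\le z_MU_M+\frac CM\sum_{i<M}z_i .$$
Therefore
$$z_M\sim2\pi/\log M. \tag{16}$$

For $M\le n$, let $H_k^M$ be the event that $\mathcal R(S_{k+\cdot}-S_k,\ S_{k+n+\cdot}-S_{k+n})$ misses $[1,M]$. It depends only on the steps in $(k,k+M]\cup(k+n,k+n+M]$, and it has probability $z_M$.

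On $A_k$, the value $S_{k+n}$ is the strict minimum of $S$ over $[k,k+n]$. Hence on $A_k$, for $1\le l\le n$, the event $A_{k+l}$ occurs exactly when $l$ belongs to the set $\mathcal R$ just displayed. Thus
$$A_k\cap N[k+1,k+M]=A_k\cap H_k^M. \tag{17}$$

**Step 2. The probability that a cluster ends.** Put $L=\lfloor n/\log^2n\rfloor$, $D=A_0\cap N[1,L]$ and $q=P(D)$. By (17),
$$q=E\big[f_{n-L}(m+S_L);\ H_0^L,\ \min_{j\le L}S_j>-m\big].$$
By Kolmogorov's inequality, $\max_{j\le L}|S_j|\le\sqrt n\,(\log n)^{-1/4}$ outside an event of probability at most $(\log n)^{-3/2}$. When this bound holds and $n$ is large, the condition on the minimum is automatic, and $f_{n-L}(m+S_L)\sim p$ uniformly. On the exceptional event we use $f_{n-L}=O(1/n)$. By (15) and (16),
$$q\sim2\pi p/\log n. \tag{18}$$

**Step 3. A second cluster nearby is unlikely.** Put $D'=D\setminus N[L+1,n+L-1]$ and $r=P(D')$. We show that $r=o(q)$.

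By (14), $P(A_0\cap A_l)\le p/\min(l,n)$. So occurrences with $n-L<l<n+L$ contribute $O(pL/n)$ to $r$.

Suppose $D'$ occurs and there is no such occurrence. Let $l$ be the last occurrence in $(L,n-L]$, and put $M=\lfloor L/2\rfloor$. By (17), the event
$$A_0\cap A_l\cap H_0^M\cap H_l^M$$
occurs. We bound its probability in three stages.

1. Integrate over the steps in $(n+M,n+l]$. Among the four events these steps affect only $A_l$, so (14) gives a factor at most $1/(l-M)$.
2. Integrate over the steps in $(l+M,n]$. Among the three remaining events these affect only $A_0$, giving a factor at most $1/(n-l-M)$.
3. The events $H_0^M$ and $H_l^M$ depend on disjoint sets of steps, giving the factor $z_M^2$.

Therefore
$$r\le O\Big(\frac{pL}n\Big)+\sum_{L<l\le n-L}\frac{4z_M^2}{l(n-l)}=O\Big(\frac{\log\log n}{n\log^2n}\Big)=o(q).$$

**Step 4. The mean.** By stationarity,
$$P(K=k)=P(N[1,k])-P(N[0,k])=P(A_0\cap N[1,k]),$$
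and $\sum_{k\ge a}P(N[a,k])=EK$ for every $a\ge0$. The event $D$ depends only on the first $n+L$ steps, and $D'$ only on the first $2n+L$ steps. Hence
$$P(K=k)\le q\,P(N[n+L,k])\qquad(k\ge L),$$
$$P(K=k)\ge q\,P(N[n+L,k])-r\,P(N[2n+L,k])\qquad(k\ge n+L).$$
Sum over $k$, using $P(K=k)\le p$ for $k<L$. This gives
$$q\,EK-r(n+EK)\le1\le Lp+q(n+EK).$$
Since $Lp\to0$, $nq\to0$ and $r=o(q)$, we get $q\,EK\to1$. By (15) and (18),
$$E\,T_n\sim\frac1q\sim\frac{\log n}{2\pi p}\sim\frac{e^{\lambda^2/2}}{\lambda\sqrt{8\pi}}\,n\log n .\qquad∎$$
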